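\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\theoremstyle{remark}
\newtheorem*{pf}{{\sl Proof}}
\newtheorem*{cpf}{{\sl Proof of Claim}}

\numberwithin{equation}{thm}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\rank{\mathrm{rank}}
\def\ch{\mathrm{char}}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\bb{\mathfrak b}
\def\w{\mathfrak w}
\def\M{\mathfrak M}

\begin{document}

\title[Undecidability for Ulrich modules]{An undecidability theorem for Ulrich modules over Gorenstein domains}
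\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ulrich module, Maximal Cohen-Macaulay module, Gorenstein ring, Undecidability}
\subjclass[2020]{13C14, 13H10, 16G10, 03D35}
\begin{abstract}
Ulrich asked in 1984 whether every Cohen-Macaulay local ring has a maximal Cohen-Macaulay module whose number of generators equals its multiplicity.
Iyengar, Ma and Walker showed that the answer is no.
This leaves the problem of telling which rings have such a module, and how large its rank must be.
To each finitely presented associative algebra $B$ over a field we attach a two-dimensional Gorenstein local domain, a complete intersection in positive characteristic, which has an Ulrich module exactly when $B$ has a nonzero finite-dimensional module.
It follows that the existence of Ulrich modules is undecidable, and that their least rank is bounded neither by a computable function of the ring nor by a function of its dimension and multiplicity.
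\end{abstract}
\maketitle

\section{Introduction}

Rings are commutative and noetherian, and modules over them are finitely generated.
The exceptions are matrix and endomorphism rings, and the associative algebras denoted by $B$.

Let $M$ be a nonzero maximal Cohen-Macaulay module over a local ring $(R,\m)$.
Its minimal number of generators $\mu(M)$ is at most its multiplicity $e(M)$, and $M$ is called an {\it Ulrich module} when the two are equal.
If a parameter ideal $Q$ is a reduction of $\m$, then $e(M)$ is the length of $M/QM$, so that $M$ is Ulrich if and only if $\m M=QM$.
Ulrich \cite{U} asked whether every Cohen-Macaulay local ring has such a module.
The basic positive results come from \cite{BHU} and \cite{HUB}:

\begin{thm}[Backelin-Brennan-Herzog-Ulrich]
A Cohen-Macaulay local ring has an Ulrich module if it has dimension one, if it has minimal multiplicity, or if its associated graded ring is a complete intersection.
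\end{thm}

Eisenbud and Schreyer \cite{ES} raised the corresponding question for projective varieties, and asked also for the smallest possible rank; see \cite{BES} for the latter problem.

The existence question turned out to have a negative answer.
Yhee \cite{Y} found complete local domains without Ulrich modules, which however are not Cohen-Macaulay.
Ulrich's own question was answered in \cite{IMW}:

\begin{thm}[Iyengar-Ma-Walker]\label{imw}
There are two-dimensional Gorenstein normal local domains, and two-dimensional complete intersection local domains, having no Ulrich module.
\end{thm}

Counterexamples for projective varieties have since been found as well; they are surveyed in \cite{A}.
With existence no longer automatic, the problems of \cite{U} and \cite{ES} take the following form.
The wording is ours.

\begin{ques}\label{q}
(1) Can one decide, from the equations of a Cohen-Macaulay local domain, whether it has an Ulrich module?\\
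(2) When it has one, can the least rank of an Ulrich module be bounded, either by a computation with the equations or in terms of the dimension and the multiplicity?
\end{ques}

We answer both parts in the negative, in the smallest possible dimension.
The reason is that Ulrich's question contains the same question about representations of an arbitrary finitely presented algebra.
Here is the qualitative part of our result.

\begin{thm*}
Let $k$ be a field and $B$ a finitely presented associative $k$-algebra.
There is a two-dimensional Gorenstein local domain $R$, essentially of finite type over $k$ and with residue field $k$, for which the following are equivalent.
\begin{enumerate}
\item[{\rm (1)}] $R$ has an Ulrich module.
\item[{\rm (2)}] The completion $\widehat R$ has an Ulrich module.
\item[{\rm (3)}] $B$ has a nonzero module of finite dimension over $k$.
\end{enumerate}
If $\ch\,k>0$, then $R$ can be taken to be a complete intersection.
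If $k$ is a prime field, then $R$ can be computed from a presentation of $B$.
\end{thm*}

The case $B=0$ gives Gorenstein domains without Ulrich modules, as in Theorem \ref{imw}.
We do not claim that our rings are normal, and we prove nothing about Question \ref{q} for normal or standard graded rings.

Section 2 starts from the idea behind Yhee's examples: passing to a subring of finite colength does not change the maximal Cohen-Macaulay modules, but does change which of them are Ulrich.
Such a subring is not Cohen-Macaulay, and the point of the section is to replace it by a Gorenstein domain.
In Section 3 we choose the subring so that it encodes $B$, and deduce the theorem and the undecidability.
Section 4 contains examples, one of which completes the answer to Question \ref{q}(2).

\section{On subrings of finite colength}

The following notation is fixed in this section.
Let $k$ be a field, $P=k[x,y]$ with the standard grading, and $\n=(x,y)$.
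Let $S=P[z]/(F)$ be a graded domain, where $\deg z=d\geq 2$ and $F$ is homogeneous and monic in $z$.
Let $N\geq2$ be an integer, which is a power of $p$ if $\ch\,k=p>0$, and put
$$
u=x^N,\qquad v=y^N,\qquad \q=(u,v)\subseteq k[u,v].
$$
Let $I$ be a homogeneous ideal of $S$ with
$$
\q S+S_{\geq 2N-1}\subseteq I\subseteq S_{\geq N},
$$
and let $C$ be the subring $k+I$ of $S$.

A homogeneous element of degree at least $N$ satisfies a homogeneous monic equation over $k[u,v]$, whose $i$th coefficient lies in $\q^i$.
Thus $I$ is integral over $\q S$.
Fix minimal homogeneous generators $c_1,\dots,c_s$ of $I$ as a $k[u,v]$-module.
As $\q I\supseteq\q^2S$, we have $s\leq\dim_kS/\q^2S$.

We shall adjoin roots repeatedly, and the first lemma lets us stay among domains.

\begin{lem}\label{eis}
Let $A$ be a finitely generated $k$-domain of positive dimension.
Let $h,w\in A$ with $w\ne0$, and let $n\geq1$.
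Then $A[Y]/(Y^n-h-wg)$ is a domain for some $g\in A$.
\end{lem}

\begin{pf}
Take a maximal ideal $\p$ such that $A_\p$ is regular and $w\notin\p$.
Since $w$ is invertible modulo $\p^2$, we can choose $g$ with $h+wg\in\p-\p^2$.
This is a prime element of the factorial ring $A_\p$, so the polynomial is irreducible over the quotient field of $A$ by Eisenstein's criterion.
The ring in question is $A$-free, hence embeds in a field.
\qed
\end{pf}

\begin{defn}\label{model}
A {\it model} is a triple $(A,T,u')$ as follows.
\begin{enumerate}
\item $T$ is a nonzero $S$-algebra which is a free $S$-module of finite rank.
\item $A$ is a finitely generated $k$-subalgebra of $T$, it is a domain, and $T$ is finite over $A$.
\item One has $v\in A\subseteq k+IT$, and $u'$ is an element of $A$ with $u'-u\in vT$.
\end{enumerate}
Its {\it rank} is the rank of $T$ over $S$, and its {\it center} is the ideal $\M=A\cap IT$.
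\end{defn}

Such a ring $T$ has dimension two.
Hence any finite homomorphism to $T$ from a two-dimensional domain is injective, a fact we use without comment.

\begin{lem}\label{up}
Let $(A,T,u')$ be a model of rank $r$ with center $\M$.
\begin{enumerate}
\item[{\rm (1)}]
One has $A/\M=k$, and $\M$ is integral over $(u',v)A$.
In particular, $\M$ is the only prime ideal of $A$ containing $u'$ and $v$.
\item[{\rm (2)}]
Let $K$ be a nonzero $S$-module which is free over $P$.
Then $M=(K\otimes_ST)_\M$ is a maximal Cohen-Macaulay $A_\M$-module with
$$
e(M)=r\dim_kK/\q K,\qquad \mu(M)\geq r\dim_kK/IK.
$$
\end{enumerate}
\end{lem}

\begin{pf}
(1) The first assertion holds because $A\subseteq k+IT$ and $IT\ne T$.
The ideal $IT$ is integral over $\q T=(u',v)T$, and integral closure of ideals contracts along integral extensions \cite[Proposition 1.6.1]{HS}.

(2) The sequence $v,u$ is regular on $K\otimes_ST\cong K^r$, and $u'$ acts as $u$ modulo $v$.
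So $v,u'$ is a regular sequence on this module.
The quotient by it is $(K/\q K)\otimes_ST$, which by (1) is unchanged by localization at $\M$.
This gives the depth and the multiplicity of $M$.
Finally, $M/\M M$ surjects onto $(K/IK)\otimes_ST$.
\qed
\end{pf}

We first find a Gorenstein model which agrees with $C$ to high order inside $T$.
The proof adapts three familiar devices: Frobenius powers, as used for set-theoretic complete intersections \cite{CN}; thickening by means of a derivation, as in Ferrand's construction \cite{F}; and the double cover defined by a canonical ideal \cite{BDS}.

\begin{prop}\label{approx}
There is a model $(A,T,u')$ of rank at most $2N^s$ such that
\begin{equation}\label{cong}
A+v^6T=C+v^6T,\qquad u'-u\in v^6T,
\end{equation}
and such that $A_\M$ is Gorenstein, and is a complete intersection if $\ch\,k>0$.
\end{prop}

\begin{pf}
Suppose first that $\ch\,k=p>0$.
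The ring $A_0=k[u,v,z^N]\subseteq C$ is a two-dimensional domain with three generators, hence a hypersurface.
It contains the $N$th power of every element of $S$.
Put $T_0=S$.
By Lemma \ref{eis} we can choose $g_i\in A_{i-1}$ successively so that
$$
A_i=A_{i-1}[Y_i]/(Y_i^N-c_i^N-v^{6N}g_i)
$$
is a domain, for $1\leq i\leq s$.
Put $T_i=T_{i-1}[Z_i]/(Z_i^N-g_i)$, and map $A_i$ to $T_i$ by $Y_i\mapsto c_i+v^6Z_i$.
Then $A_s$ is a complete intersection, and $(A_s,T_s,u)$ has the required properties.

From now on let $\ch\,k=0$.
Using Lemma \ref{eis}, adjoin to $S$ successively elements $Y_1,\dots,Y_s$ with $Y_i^2=v^{12}g_i$, so that the resulting ring $S'$ is a domain.
Adjoining instead $Z_i$ with $Z_i^2=g_i$, we get a free $S$-algebra $T'$ of rank $2^s$, which contains $S'$ via $Y_i\mapsto v^6Z_i$.
Write $(Y)$ for the ideal $(Y_1,\dots,Y_s)S'$.

Regard $S/vS$ as an $S'$-module on which $(Y)$ acts as zero.
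Let $E$ be the Euler derivation of $S$, which multiplies a homogeneous element by its degree.
The equations defining $S'$ lie in the square of the ideal $(v,Y_1,\dots,Y_s)$.
Therefore there is a derivation
$$
\delta:S'\to S/vS,\qquad \delta(f)=E(f)\ \text{ for }f\in S,\qquad\delta(Y_i)=c_i.
$$
Its kernel $A'$ is a subring of $S'$.
It contains $vS'$, because $E(v)=Nv$.

\setcounter{claim}{0}
\begin{claim}\label{c1}
One has $A'+(Y)=C+(Y)$.
\end{claim}

\begin{cpf}
The image of $(Y)$ under $\delta$ is $I/vS$.
So an element $f\in S$ lies in $A'+(Y)$ if and only if $E(f)\in I$.
Since $I$ is homogeneous and $\ch\,k=0$, this means $f\in k+I$.
As $S'=S+(Y)$, the claim follows.
\qed
\end{cpf}

Choose $u'\in A'$ with $u'-u\in(Y)$.

\begin{claim}
The triple $(A',T',u')$ is a model satisfying \eqref{cong}, and $A'$ is Cohen-Macaulay at the center $\M'$.
\end{claim}

\begin{cpf}
The ideal $(Y)$ is nilpotent modulo $vS'$, so $S'/vS'$ is finite over $k[u']$.
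Since $vS'\subseteq A'$, the ring $S'$ is finite over $A'$, and $A'$ is finitely generated by the Artin-Tate lemma.
Claim \ref{c1} and the inclusion $(Y)\subseteq v^6T'$ show that we have a model satisfying \eqref{cong}.

The sequence $v,u'$ is regular on $S'$, because $v,u$ is regular and $u'-u$ is nilpotent modulo $v$.
The $A'$-linear map $\delta$ embeds $S'/A'$ in $S/vS$, on which $u'$ is regular.
The depth lemma now shows that $A'_{\M'}$ has depth two.
\qed
\end{cpf}

Take an ideal $\w$ of $A'$ whose localization at $\M'$ is a canonical module.
Choose $g\in A'$ such that $A'[Y]/(Y^2-v^{12}g)$ is a domain, and let $A$ be its subring $A'\oplus\w Y$.
Put $T=T'[Z]/(Z^2-g)$ and map $Y$ to $v^6Z$.
Then $(A,T,u')$ is a model of rank $2^{s+1}$ satisfying \eqref{cong}.
By Lemma \ref{up}(1) its center $\M$ is the only prime over $\M'$, so $A_\M=A_{\M'}$ is Cohen-Macaulay.
The projection $A\to\w$ induces the $A$-linear map
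$$
A\to\Hom_{A'}(A,\w),\qquad a+wY\mapsto(a'+w'Y\mapsto aw'+a'w).
$$
After localization at $\M'$ this map is bijective, since a canonical module has only scalar endomorphisms.
The localized target is the canonical module of $A_\M$ \cite[Theorem 3.3.7]{BH}.
Hence $A_\M$ is Gorenstein.
\qed
\end{pf}

The congruence \eqref{cong} takes place in $T$, which does not act on $A$-modules.
Adjoining sixth roots turns it into a congruence modulo a power of the center.

\begin{prop}\label{root}
There is a model $(A,T,u')$, with center $\M$, having the following properties.
\begin{enumerate}
\item[{\rm (1)}] The ring $R=A_\M$ is Gorenstein, and is a complete intersection if $\ch\,k>0$.
\item[{\rm (2)}] There is a $k$-algebra homomorphism $\alpha:C\to A/\M^6$ sending $u$ and $v$ to the classes of $u'$ and $v$.
\item[{\rm (3)}] The multiplicity of $R$ is bounded by a number depending only on $S$ and $N$.
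\end{enumerate}
\end{prop}

\begin{pf}
Let $(A_0,T_0,u')$ be given by Proposition \ref{approx}.
Denote its center by $\M_0$ and the multiplicity of $(A_0)_{\M_0}$ by $e_0$.
Since $A_0\subseteq T_0$, Lemma \ref{up}(2) with $K=S$ gives $e_0\leq 2N^s\dim_kS/\q S$.

Put $\bb=A_0\cap v^6T_0$.
The element $u'$ is regular on $T_0/v^6T_0$, hence on $A_0/\bb$.
Thus $\bb_{\M_0}$ is a maximal Cohen-Macaulay ideal, and so it is generated by elements $h_1,\dots,h_l\in\bb$ with $l\leq e_0$.
Write $h_j=v^6h_j'$ with $h_j'\in T_0$.
Choose $g_j\in A_{j-1}$ successively so that
$$
A_j=A_{j-1}[Y_j]/(Y_j^6-h_j-v^6g_j)
$$
is a domain.
Put $T_j=T_{j-1}[Z_j]/(Z_j^6-h_j'-g_j)$ and map $Y_j$ to $vZ_j$.
Then $(A,T,u')=(A_l,T_l,u')$ is a model.

The ring $R$ is a localization of a ring obtained from $(A_0)_{\M_0}$ by adjoining roots of monic polynomials, which proves (1).
Its multiplicity is the length of $A/(u',v)A$, which is $6^le_0$.
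This proves (3).

Both $v$ and $Y_j$ lie in $\M$, so $h_j=Y_j^6-v^6g_j$ lies in $\M^6$.
Hence $\bb\subseteq\M^6$.
By \eqref{cong} we can now form the composite
$$
\alpha:C\to(C+v^6T_0)/v^6T_0=(A_0+v^6T_0)/v^6T_0\cong A_0/\bb\to A/\M^6,
$$
and (2) follows.
\qed
\end{pf}

A maximal Cohen-Macaulay $C$-module is automatically an $S$-module, and is free over $P$.
We need a truncated version of this fact.

\begin{lem}\label{trunc}
Let $H$ be a $C$-module which is annihilated by $\q^6$ and free over $k[u,v]/\q^6$.
Assume $IH\subseteq\q H$.
Then $H/\q H$ has a structure of $S/I$-module, and with this structure it is free over $P/\q P$.
\end{lem}

\begin{pf}
For $j\leq5$ and $a,b\in H$, freeness gives the following two rules.
\begin{enumerate}
\item[(i)] If $ua\in\q^{j+1}H$, then $a\in\q^jH$.
\item[(ii)] If $ua-vb\in\q^{j+1}H$, then $a\equiv vc$ and $b\equiv uc$ modulo $\q^jH$ for some $c\in H$.
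\end{enumerate}

\setcounter{claim}{0}
\begin{claim}
The action of $C$ on $H'=H/\q^4H$ extends to an action of $S$.
\end{claim}

\begin{cpf}
Let $f\in S$ and $h\in H$.
The elements $uf$ and $vf$ belong to $I$, and $u\cdot(vf)h=v\cdot(uf)h$.
By (ii) there is $c\in H$ with
$$
uc\equiv(uf)h\pmod{\q^5H}.
$$
By (i) the class of $c$ in $H'$ is unique; call it $f\cdot h$.
This operation is biadditive, and it is the given one for $f\in C$.
It depends only on the class of $h$ in $H'$, because $I\q^4H\subseteq\q^5H$.

For associativity, let $c'$ represent $f'\cdot h$ and let $c$ represent $f\cdot c'$.
Both $u$ and $uf$ annihilate $\q^5H$, so
$$
u^2c=u\cdot(uf)c'=(uf)\cdot uc'=(uf)(uf')h=u\cdot(uff')h.
$$
Rule (i) gives $uc\equiv(uff')h$ modulo $\q^5H$, as needed.
\qed
\end{cpf}

\begin{claim}\label{soc}
If $h\in H'$ and $x^{N-1}y^{N-1}h\in\q H'$, then $h\in\n H'$.
\end{claim}

\begin{cpf}
Rules (i) and (ii) hold in $H'$ for $j\leq3$.
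Write $x^{N-1}y^{N-1}h=ua+vb$.
Multiplication by $x$ gives $u(y^{N-1}h-xa)=v(xb)$.
Hence $y^{N-1}h-xa\equiv vc$ modulo $\q^3H'$ for some $c$.
With $h'=h-yc$ this reads $y^{N-1}h'\equiv xa$.

Multiplication by $x^{N-1}y$ gives $v(x^{N-1}h')\equiv u(ya)$ modulo $\q^3H'$.
Hence $x^{N-1}h'\equiv uc'$ modulo $\q^2H'$ for some $c'$.
Multiplying by $x$ once more, we get $u(h'-xc')\in\q^2H'$.
So $h-yc-xc'\in\q H'$, and $h\in\n H'$.
\qed
\end{cpf}

The $S$-module $H'/\q H'=H/\q H$ is annihilated by $I$.
The socle of $P/\q P$ is spanned by $x^{N-1}y^{N-1}$.
Claim \ref{soc} therefore says that a minimal free cover of $H/\q H$ over $P/\q P$ is injective on the socle.
So the cover is an isomorphism.
\qed
\end{pf}

\begin{thm}\label{transfer}
Let $(A,T,u')$ be a model of rank $r$ satisfying conditions {\rm (1)} and {\rm (2)} of Proposition \ref{root}, and put $R=A_\M$.
\begin{enumerate}
\item[{\rm (1)}]
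If $M$ is an Ulrich module over $R$ or $\widehat R$, then there is an $S/I$-module $L$ which is free over $P/\q P$ and has $\dim_kL=\mu(M)$.
\item[{\rm (2)}]
If $K$ is a nonzero $S$-module which is free over $P$, then there is a maximal Cohen-Macaulay $R$-module $M$ with
$$
e(M)=r\dim_kK/\q K,\qquad e(M)-\mu(M)\leq r\dim_kIK/\q K.
$$
\end{enumerate}
\end{thm}

\begin{pf}
The second assertion is Lemma \ref{up}(2).
For the first, Lemma \ref{up}(1) gives $\M M=(u',v)M$.
Regard $H=M/\M^6M=M/(u',v)^6M$ as a $C$-module through $\alpha$.
Since $u',v$ is an $M$-regular sequence, $H$ is free over $k[u,v]/\q^6$.
Every element of $I$ has a power in $\q C$, so $\alpha(I)\subseteq\M/\M^6$ and $IH\subseteq\q H$.
Now apply Lemma \ref{trunc} and take $L=H/\q H=M/\M M$.
\qed
\end{pf}

\begin{rem}\label{eff}
Let $k$ be a prime field.
The rings $T$ constructed above are towers of monic extensions of $S$.
Given such a tower, a presentation of $A$, and formulas for $A\to T$, $u'$, $v$ and $\alpha$, one can test all the hypotheses of Theorem \ref{transfer} by Gr\"obner basis computations \cite{GP}.
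Indeed, they involve only primality, finiteness and kernels of homomorphisms, ideal membership, regular sequences, and properties of the finite-dimensional algebra $A/(u',v)A$.
Suitable data exist by Proposition \ref{root}.
So a search through all candidates computes a ring $R$ as in Theorem \ref{transfer} from $S$, $N$ and $I$.
\end{rem}

\section{Main theorem}

In this section $k$ is any field and $B$ is a finitely presented associative $k$-algebra.
After adding a generator for each subword occurring in the relations, we may assume that the relations have degree at most two.
Let $a_1,\dots,a_n$ be the generators and put $a_0=1$.
Then $B$ is defined by the relations
$$
\gamma(a):=\sum_{i,j=0}^n\gamma_{ij}a_ia_j=0\qquad(\gamma\in\Gamma),
$$
where $\Gamma$ is a finite set of matrices over $k$.
We include in $\Gamma$ the matrices of the trivial relations $a_ia_0-a_0a_i$.

Our aim is to express these relations as linear conditions on the powers of a single matrix.
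Take commuting variables $\xi_{ab}$ for $1\leq a,b\leq5$ and $\eta_i,\zeta_i$ for $1\leq i\leq n$.
Let $E_{ab}$ be the matrix units of $\mathrm M_5(k)$, and put $\xi=\sum\xi_{ab}E_{ab}$.
Let $\Sigma$ be the set of monomials $\xi_{ab}\lambda\lambda'$ such that
\begin{itemize}
\item $\lambda=1$, or $a=4$ and $\lambda$ is some $\eta_i$, or $a=3$ and $\lambda$ is some $\zeta_i$;
\item $\lambda'=1$, or $b=1$ and $\lambda'$ is some $\eta_i$, or $b=5$ and $\lambda'$ is some $\zeta_i$.
\end{itemize}
We give names to the following members of $\Sigma$:
$$
\sigma_0=\xi_{12},\quad\sigma_i=\xi_{42}\eta_i,\qquad\tau_0=\xi_{23},\quad\tau_i=\xi_{25}\zeta_i\qquad(1\leq i\leq n).
$$

\begin{defn}\label{adm}
Let $V$ be a finite-dimensional $k$-space.
Let $\Theta$ be a polynomial with coefficients in $\End_k(V)$ all of whose monomials lie in $\Sigma$.
Write $[\Theta^j]_w$ for the coefficient of a monomial $w$ in $\Theta^j$.
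Let $\rho:\mathrm M_5(k)\to\End_k(V)$ be the linear map with $\rho(E_{ab})=[\Theta]_{\xi_{ab}}$.
We call $\Theta$ {\it admissible} if the following hold.
\begin{enumerate}
\item[(A1)] $\rho(1)=1$, and $\rho(\xi)^j=\rho(\xi^j)$ as polynomials for $j=2,3$.
\item[(A2)] $[\Theta^2]_{\sigma_i\xi_{22}}=[\Theta]_{\sigma_i}$ and $[\Theta^2]_{\sigma_i\xi_{33}}=[\Theta^2]_{\sigma_i\xi_{32}}=0$ for $0\leq i\leq n$.
\item[(A3)] $\sum_{i,j}\gamma_{ij}[\Theta^2]_{\sigma_i\tau_j}=0$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{defn}

The polynomial $\rho(\xi)^j$ is the part of $\Theta^j$ involving no $\eta_i$ or $\zeta_i$.
Hence admissibility is a finite list of equations
\begin{equation}\label{lin}
\sum_{j=0}^3\sum_wc_{j,w}[\Theta^j]_w=0,
\end{equation}
where $w$ runs over the products of $j$ members of $\Sigma$, and the scalars $c_{j,w}$ do not depend on $V$ or $\Theta$.

Each member of $\Sigma$ involves exactly one variable $\xi_{ab}$.
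No $\eta_i$ can accompany $\xi_{22}$, $\xi_{33}$, $\xi_{32}$, $\xi_{23}$ or $\xi_{25}$, and no $\zeta_i$ can accompany $\xi_{12}$ or $\xi_{42}$.
So each product $ww'$ displayed in (A2) and (A3) has, up to order, no other factorization in $\Sigma$.
For these products we therefore have
\begin{equation}\label{anti}
[\Theta^2]_{ww'}=[\Theta]_w[\Theta]_{w'}+[\Theta]_{w'}[\Theta]_w.
\end{equation}

\begin{lem}\label{build}
Let $\varphi_1,\dots,\varphi_n$ be endomorphisms of a finite-dimensional $k$-space $W$, and put $\varphi_0=1$.
There is a polynomial $\Theta$ as in Definition \ref{adm}, with $V=W^5$, which has the following properties.
\begin{enumerate}
\item[{\rm (1)}] It is a root of the polynomial $\det(z-\xi)$.
\item[{\rm (2)}] It satisfies {\rm (A1)} and {\rm (A2)}, and the left side of {\rm (A3)} equals $\gamma(\varphi)E_{13}$.
\end{enumerate}
\end{lem}

\begin{pf}
Put $U=(\sum_{i\geq1}\eta_i\varphi_i)E_{14}-(\sum_{i\geq1}\zeta_i\varphi_i)E_{53}$.
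Then $U^2=0$, so
$$
\Theta=(1+U)\,\xi\,(1-U)
$$
is conjugate to $\xi$.
Thus (1) follows from the Cayley-Hamilton theorem.
Expanding the product, we see that all monomials of $\Theta$ lie in $\Sigma$, and that
$$
[\Theta]_{\xi_{ab}}=E_{ab},\qquad[\Theta]_{\sigma_i}=\varphi_iE_{12},\qquad[\Theta]_{\tau_i}=\varphi_iE_{23}.
$$
The first equality gives (A1), and the rest of (2) follows from \eqref{anti}.
\qed
\end{pf}

For the converse we use a theorem of Jacobson and Rickart \cite[Theorem 7]{JR}.
Let $\rho$ be an additive map from a matrix ring of size at least two to a ring, with $\rho(f^2)=\rho(f)^2$ and $\rho(fgf)=\rho(f)\rho(g)\rho(f)$ for all $f,g$.
The theorem says that $\rho=\rho^++\rho^-$, where $\rho^+$ is a homomorphism, $\rho^-$ is an antihomomorphism, and the images of $\rho^+$ and $\rho^-$ annihilate each other.

\begin{lem}\label{extract}
Suppose that there is an admissible $\Theta$ on a space $V\neq0$.
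Then $B$ has a nonzero module of dimension at most $\dim_kV$.
\end{lem}

\begin{pf}
By (A1) the map $\rho$ preserves squares, and hence expressions $fg+gf$.
Substitute $f+tg$ for $\xi$ in $\rho(\xi)^3=\rho(\xi^3)$ and compare the coefficients of $t$.
This shows that $\rho$ preserves $f^2g+fgf+gf^2$, and hence $fgf$.
So $\rho=\rho^++\rho^-$ as above, and one of the summands is nonzero.
The transpose of $\Theta$ is admissible on the dual space, and transposition exchanges the two summands.
Thus we may assume $\rho^+\neq0$.
Put
$$
e_{ab}=\rho^+(E_{ab}),\qquad p_a=\rho(E_{aa}),\qquad s_i=[\Theta]_{\sigma_i},\qquad t_i=[\Theta]_{\tau_i}.
$$
The $p_a$ are orthogonal idempotents.
By \eqref{anti}, condition (A2) reads
$$
s_ip_2+p_2s_i=s_i,\qquad s_ip_3+p_3s_i=0,\qquad s_i\rho(E_{32})+\rho(E_{32})s_i=0.
$$

\setcounter{claim}{0}
\begin{claim}\label{peirce}
One has $s_ie_{31}=0$ and $e_{11}s_i=e_{11}s_ie_{22}$.
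\end{claim}

\begin{cpf}
The first equation above gives $p_3s_ip_3=0$, and then the second gives $s_ip_3=0$.
Hence $s_ie_{31}=s_ip_3e_{31}=0$.

The first equation also gives $e_{11}s_i=e_{11}s_ip_2$, and the third gives $e_{11}s_i\rho(E_{32})=0$.
Now
$$
p_2-e_{22}=\rho^-(E_{23}E_{32})=\rho^-(E_{32})\rho^-(E_{23})=\rho(E_{32})\rho^-(E_{23}).
$$
Therefore $e_{11}s_i(p_2-e_{22})=0$, which proves the claim.
\qed
\end{cpf}

Consider the endomorphisms $\varphi_i=e_{11}s_ie_{21}$ and $\psi_j=e_{12}t_je_{31}$ of the nonzero space $W=e_{11}V$.
Both $\varphi_0$ and $\psi_0$ are the identity of $W$.
By Claim \ref{peirce},
$$
e_{11}(s_it_j+t_js_i)e_{31}=e_{11}s_ie_{22}t_je_{31}=\varphi_i\psi_j.
$$
So (A3) and \eqref{anti} give $\sum\gamma_{ij}\varphi_i\psi_j=0$ for all $\gamma\in\Gamma$.
The trivial relations in $\Gamma$ yield $\varphi_i=\psi_i$.
Thus $a_i\mapsto\varphi_i$ makes $W$ a $B$-module.
\qed
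\end{pf}

Next we reduce the number of variables to two by a Kronecker substitution.
List the variables $\xi_{ab},\eta_i,\zeta_i$, beginning with $\xi_{12},\xi_{23},\xi_{34},\xi_{45},\xi_{51}$, and give them the weights $1,7,7^2,\dots$ in this order.
Denote the weight of a monomial $w$ by $|w|$, and let $d$ be the largest weight of a member of $\Sigma$.
For $\Theta$ as in Definition \ref{adm}, put
$$
\overline\Theta=\sum_{w\in\Sigma}[\Theta]_w\,x^{|w|}y^{d-|w|}.
$$
Let $j\leq3$.
All exponents in a product of $j$ members of $\Sigma$ are at most $6$, so distinct such products have distinct weights.
Hence, for each such product $w$,
\begin{equation}\label{kron}
\text{the coefficient of $x^{|w|}y^{jd-|w|}$ in $\overline\Theta^{\,j}$ is $[\Theta^j]_w$.}
\end{equation}
Set $F=\det(z-\overline\xi)$ and $S=k[x,y,z]/(F)$, where $\deg z=d$.

\begin{lem}\label{irr}
The ring $S$ is a domain.
\end{lem}

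\begin{pf}
The polynomial $F$ is homogeneous and monic in $z$, so it suffices to show that $F(x,1,z)$ is irreducible over $k(x)$.
In the expansion of the determinant, the cycle formed by the first five variables contributes $-x^{2801}$.
Every other term except $z^5$ involves some other variable, and so is divisible by $x^{7^5}$.
Since $2801<7^5$, the $x$-adic Newton polygon is one segment, whose slope is $2801/5$ up to sign.
As $5$ does not divide $2801$, the polynomial is irreducible.
\qed
\end{pf}

Let $N$ be the least integer greater than $3d$, or the least such power of $p$ if $\ch\,k=p>0$.
We use the symbols $P$, $\n$ and $\q$ of Section 2.
For $0\leq j\leq3$ and $0\leq a\leq jd$ put
$$
\theta_{j,a}=x^{N-1-a}y^{N-1-(jd-a)}z^j\in S_{2N-2}.
$$
Let $I$ be the ideal generated by $\q S$, by $S_{\geq2N-1}$, and by
\begin{itemize}
\item the elements $\theta_{1,a}$ such that $a$ is not the weight of a member of $\Sigma$;
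\item the elements $\sum c_{j,w}\theta_{j,|w|}$, one for each of the equations \eqref{lin}.
\end{itemize}
The data $S$, $N$ and $I$ satisfy the assumptions of Section 2.

\begin{prop}\label{code}
\begin{enumerate}
\item[{\rm (1)}]
If $L$ is a nonzero $S/I$-module which is free over $P/\q P$, then $B$ has a nonzero module of dimension at most $\dim_kL$.
\item[{\rm (2)}]
For any endomorphisms $\varphi_1,\dots,\varphi_n$ of a finite-dimensional $k$-space $W$, there is an $S$-module $K$, free of rank $5\dim_kW$ over $P$, with
$$
\dim_kIK/\q K\leq\sum_{\gamma\in\Gamma}\rank\,\gamma(\varphi).
$$
\end{enumerate}
\end{prop}

\begin{pf}
We begin with a remark.
Suppose that $S$ acts on $(P/\q P)\otimes_kV$, extending the action of $P$, and that $z$ acts as a matrix with entries in $\n^d$.
Let $Z$ be the component of degree $d$ of this matrix.
The ring $P/\q P$ vanishes above degree $2N-2$, and in that degree it is spanned by $x^{N-1}y^{N-1}$.
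Hence $\theta_{j,a}$ acts as $x^{N-1}y^{N-1}$ times the coefficient of $x^ay^{jd-a}$ in $Z^j$.

(1) Write $L=(P/\q P)\otimes_kV$.
Since $z\n^{2N-1-d}\subseteq I$, the entries of the matrix of $z$ are annihilated by $\n^{2N-1-d}$.
The annihilator of this ideal in $P/\q P$ is $\n^d/\q P$, so the remark applies.
The first family of generators of $I$ shows that $Z=\overline\Theta$ for some $\Theta$ with monomials in $\Sigma$.
By \eqref{kron}, the second family shows that $\Theta$ is admissible.
Now apply Lemma \ref{extract}.

(2) Take $\Theta$ from Lemma \ref{build}.
Then $F(x,y,\overline\Theta)=0$, so $K=P\otimes_kW^5$ is a graded $S$-module on which $z$ acts as $\overline\Theta$.
We have $S_{\geq2N-1}K\subseteq\n^{2N-1}K\subseteq\q K$.
By the remark and \eqref{kron}, the remaining generators of $I$ act on $K/\q K$ as zero, except those coming from (A3).
These act as $x^{N-1}y^{N-1}\gamma(\varphi)E_{13}$, and the image of such a map has dimension $\rank\,\gamma(\varphi)$.
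\qed
\end{pf}

We can now state the main theorem in its quantitative form.

\begin{thm}\label{main}
Let $B$ be presented by $n$ generators and relations $\Gamma$ as above.
There are positive integers $c,r$ and a two-dimensional Gorenstein local domain $R$, essentially of finite type over $k$ and with residue field $k$, having the following properties.
\begin{enumerate}
\item[{\rm (1)}]
If $M$ is an Ulrich module over $R$ or $\widehat R$, then $B$ has a nonzero module of dimension at most $\mu(M)$.
\item[{\rm (2)}]
For any endomorphisms $\varphi_1,\dots,\varphi_n$ of a nonzero finite-dimensional $k$-space $W$, there is a maximal Cohen-Macaulay $R$-module $M$ with
$$
e(M)=c\dim_kW,\qquad e(M)-\mu(M)\leq r\sum_{\gamma\in\Gamma}\rank\,\gamma(\varphi).
$$
In particular, $M$ is Ulrich if the $\varphi_i$ define a $B$-module.
\item[{\rm (3)}]
The multiplicity of $R$ is bounded by a number depending only on $n$ and $k$.
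\item[{\rm (4)}]
If $\ch\,k>0$, then $R$ is a complete intersection.
\end{enumerate}
If $k$ is a prime field, then a ring satisfying {\rm (1)}, {\rm (2)} and {\rm (4)} can be computed from $\Gamma$.
\end{thm}

\begin{pf}
Apply Proposition \ref{root} to $S$, $N$ and $I$.
Let $r$ be the rank of the resulting model, and put $c=5rN^2$.
Assertions (1) and (2) follow by combining Theorem \ref{transfer} with Proposition \ref{code}.
Assertions (3) and (4) follow from Proposition \ref{root}, because $S$ and $N$ depend only on $n$ and $k$.
The last assertion is Remark \ref{eff}.
\qed
\end{pf}

The completion of an Ulrich module is Ulrich, so the theorem of the introduction follows.

To apply it, we use the theorem of Bridson and Wilton \cite{BW} that no algorithm decides whether a finitely presented group has a nontrivial finite quotient.

\begin{cor}\label{undec}
Let $k$ be a prime field.
Consider the two-dimensional Gorenstein local domains given as localizations of finitely presented commutative $k$-algebras at $k$-rational points.
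\begin{enumerate}
\item[{\rm (1)}] No algorithm decides whether such a ring has an Ulrich module.
\item[{\rm (2)}] No algorithm computes, for each such ring $R$, an integer which bounds the least rank of an Ulrich $R$-module whenever one exists.
\end{enumerate}
If $\ch\,k>0$, the same holds for complete intersection domains.
\end{cor}

\begin{pf}
Let $G$ be a finitely presented group and $g$ one of its generators.
Let $B$ be obtained from the group algebra $kG$ by freely adjoining $b_1,b_2,b_1',b_2'$ subject to
$$
b_1(g-1)b_1'+b_2(g-1)b_2'=1.
$$
On a nonzero finite-dimensional $B$-module, $g$ acts nontrivially.
Since finitely generated linear groups are residually finite, $g$ then survives in a finite quotient of $G$.
Conversely, suppose that $g$ survives in a finite quotient $\overline G$.
The rank of $g-1$ on $k\overline G$ is then at least $|\overline G|/2$.
So the displayed equation can be solved in $\End_k(k\overline G)$, and $k\overline G$ becomes a $B$-module.

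Letting $g$ run over the generators of $G$, we see from \cite{BW} that no algorithm decides whether a finitely presented $k$-algebra has a nonzero finite-dimensional module.
Assertion (1) now follows from Theorem \ref{main}.

Suppose that an algorithm as in (2) exists, and let $b$ be its output for the ring $R$ attached to $B$.
An Ulrich module $M$ has $\mu(M)=e(R)\,\rank\,M$.
By Theorem \ref{main}, if $B$ has a nonzero finite-dimensional module, then it has one of dimension at most $b\,e(R)$, a number which we can compute.
We can test whether the relations of $B$ have a solution in matrices of a given size over the algebraic closure of $k$.
Any such solution is defined over a finite extension of $k$, and so gives a finite-dimensional $B$-module.
Thus we could decide the undecidable problem above.
\qed
\end{pf}

\section{Examples}

In this last section $k$ has characteristic zero, and we apply Theorem \ref{main} to two classical algebras.

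\begin{ex}
For $\lambda\in k$, let $B_\lambda$ be generated by $e,f,h$ subject to
$$
[h,e]=2e,\qquad[h,f]=-2f,\qquad[e,f]=h,\qquad h^2+2ef+2fe=\lambda,
$$
and let $R_\lambda$ be a ring attached to it by Theorem \ref{main}.
The number of generators does not depend on $\lambda$, so there is an integer $e_1$ with $e(R_\lambda)\leq e_1$ for all $\lambda$.

The finite-dimensional $\mathfrak{sl}_2$-modules are semisimple, and the Casimir element $h^2+2ef+2fe$ acts as $l^2-1$ on the simple module of dimension $l$.
Hence $R_\lambda$ has an Ulrich module if and only if $\lambda=l^2-1$ for a positive integer $l$.
In that case every Ulrich $R_\lambda$-module has at least $l$ generators, and therefore has rank at least $l/e_1$.

So the least rank of an Ulrich module is unbounded among the two-dimensional Gorenstein local domains of multiplicity at most $e_1$ that have one.
Together with Corollary \ref{undec}, this answers Question \ref{q}.
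\end{ex}

\begin{ex}
Let $B$ be the Weyl algebra, with generators $a_1,a_2$ and the relation $a_2a_1-a_1a_2=1$.
Taking traces shows that $B$ has no nonzero finite-dimensional module.
So the attached Gorenstein domain $R$ has no Ulrich module, and neither does $\widehat R$.

On $W=k[t]/(t^l)$, let $\varphi_1$ be multiplication by $t$, and define $\varphi_2$ by $\varphi_2(t^i)=it^{i-1}$ for $0\leq i<l$.
Then $\varphi_2\varphi_1-\varphi_1\varphi_2-1$ has rank one.
Theorem \ref{main}(2) gives maximal Cohen-Macaulay $R$-modules $M_l$ with
$$
e(M_l)=cl,\qquad 1\leq e(M_l)-\mu(M_l)\leq r.
$$
Thus the infimum of $e(M)/\mu(M)$ over all nonzero maximal Cohen-Macaulay $R$-modules equals $1$ and is not attained.
In the terminology of Ma \cite{M}, the modules $M_l$ form a lim Ulrich sequence over a Gorenstein domain which has no Ulrich module.
\end{ex}

\end{document}
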